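\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\nklt}{Nklt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\conv}{conv}
\newcommand{\ddc}{dd^c}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}

\title{\bf A J\o rgensen--Thurston theorem for K\"ahler--Einstein metrics on quasi-projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

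\begin{abstract}
Consider the complete K\"ahler--Einstein metrics of Ricci curvature $-1$ on quasi-projective manifolds of dimension $n$. We prove that their volumes form a well-ordered set of order type $\omega^{\omega^{n-1}}$. For surfaces this is $\omega^\omega$, as for hyperbolic $3$-manifolds. Our second result is that, among manifolds with isolated cusps, a bound on the volume leaves only finitely many diffeomorphism types. In general, from dimension three on, it does not even bound the second Betti number. The proofs rest on a rigidity property of log canonical models and on an iterated toric Dehn filling.
\end{abstract}

\noindent\textbf{\textit{Keywords:}} K\"ahler--Einstein metrics, cusps, Dehn filling, log canonical volumes, order type.

\noindent\textbf{\textit{Mathematics Subject Classification 2020:}} 32Q20, 14E30, 53C25.

\section{Introduction}

Let $M$ be a quasi-projective manifold of dimension $n$. Write $M=X\setminus D$, where $X$ is a projective manifold and $D$ is a simple normal crossing (snc) divisor, possibly empty. By Yau's Schwarz lemma \cite{Yau}, $M$ carries at most one complete K\"ahler metric $\eta$ with $\ric\eta=-\eta$. If there is one, we call $M$ a \emph{K\"ahler--Einstein manifold} and put $\vol(M):=\int_M\eta^n$. This number is finite and depends only on $M$. The object of this paper is the set
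$$\V_n:=\{\vol(M): M\text{ is a K\"ahler--Einstein manifold of dimension }n\}.$$

The existence theory is now well developed. Building on Cheng--Yau \cite{CY}, Kobayashi \cite{Kob} constructed $\eta$ when $K_X+D$ is ample, and Tian--Yau \cite{TY} weakened this hypothesis. For $K_X+D$ big, Berman--Guenancia \cite{BG} found a canonical singular K\"ahler--Einstein metric of volume $\vol(K_X+D)$. Dang--Vu \cite{DV} proved that it is the limit of conic K\"ahler--Einstein metrics as the angle tends to zero, and that it is almost complete when $K_X+D$ is also nef. Recently Fu--Song \cite{FS} identified its metric completion with the klt locus of the log canonical model.

For hyperbolic $3$-manifolds, the passage between cone angles and cusps leads to a global theorem. J\o rgensen and Thurston showed that the volumes form a well-ordered set of order type $\omega^\omega$, and that they accumulate through Dehn filling \cite{Thu,Gro}. Here $\omega$ is the first infinite ordinal.

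Parts of this picture are known on the complex side. The volumes of log canonical pairs with reduced boundary satisfy the descending chain condition, by Alexeev \cite{Ale} for surfaces and by Hacon--McKernan--Xu \cite{HMX13,HMX14} in general. Alexeev--Liu \cite{AL} produced accumulation points of every finite order by blowing up corners of the boundary. Shao \cite{Shao} found log canonical volumes, already for surfaces, that accumulate to infinite order. Lee--Li--Liu \cite{LLL} showed that the construction of Alexeev--Liu is a Dehn filling in the metric sense. These works allow klt singularities, which lie at finite distance, and they do not determine an order type. Our first main result does so for complete metrics on manifolds, in all dimensions.

\begin{theorem}\label{thm:main}
For every $n\ge1$, the set $\V_n$ is well ordered and has order type
$$\omega^{\omega^{n-1}}.$$
The volumes of those metrics which have bounded curvature already form a set of this order type.
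\end{theorem}

For $n=1$ this is the Gauss--Bonnet formula. For $n=2$ we recover the ordinal of J\o rgensen and Thurston. In particular, volumes of K\"ahler--Einstein surfaces never accumulate to infinite order, in contrast with \cite{Shao}. Well-ordering follows from \cite{HMX14} once $\vol(M)$ is identified with $\vol(K_X+D)$. The new content is the order type, for which both the upper and the lower bound have to be proved.

We turn to topology. By Wang \cite{Wang}, only finitely many ball quotients of dimension $n\ge2$ have volume below a given bound. A K\"ahler--Einstein manifold $M$ is an open subset of its log canonical model $Y$ (Proposition \ref{prop:model}). We say that $M$ has \emph{isolated cusps} if $Y\setminus M$ is finite. Neat ball quotients and neat Hilbert modular varieties are examples. Our second main result extends Wang's finiteness to this class, with no assumption on the curvature or on the type of the cusps.

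\begin{theorem}\label{thm:wang}
Let $n\ge2$ and $V>0$. The K\"ahler--Einstein manifolds of dimension $n$ with isolated cusps and volume at most $V$ have only finitely many volumes and finitely many diffeomorphism types.
\end{theorem}

For general cusps there is no analogue of Gromov's bound of the Betti numbers by the volume in negative sectional curvature \cite{BGS}.

\begin{theorem}\label{thm:betti}
For every $n\ge3$ there are K\"ahler--Einstein manifolds of dimension $n$ with volume less than $2^n$ and arbitrarily large second Betti number.
\end{theorem}

Let us describe the proofs. Following \cite{HMX13}, the manifolds of bounded volume are encoded by lower sets in finitely many unions of copies of $\N^k$, $k\le n$. Completeness imposes a condition on these sets. We show that the condition is closed, using the algebraic counterpart of the conic approximation in \cite{DV}. The main step is Proposition \ref{prop:rigid}: two nested lower sets satisfying the condition are equal as soon as they agree at infinity. This reduces the combinatorics by one dimension and gives the upper bound and Theorem \ref{thm:wang}.

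For the lower bound we fill corners of a hyperplane arrangement by toric divisors. The difficulty is to do this to transfinite depth without creating a singular point in the interior.

The upper bound and Theorem \ref{thm:wang} use the finite generation of log canonical rings. This follows from the good minimal model theorem in the recent preprints \cite{OAI,HJL}. The construction of examples does not depend on it.

\medskip
\noindent\textbf{Conventions.} We put $\ddc=\frac{i}{2\pi}\partial\bar\partial$ and $\ric\eta=-\ddc\log\eta^n$. The letters $c,C$ denote positive constants in estimates. We write $\N=\{0,1,\dots\}$, and inequalities between vectors are coordinatewise. Birational terminology follows \cite{KM}. The $\alpha$-th Cantor--Bendixson derivative of a closed set $K$ is $K^{(\alpha)}$. A closed well-ordered set $K\subset\R$ is homeomorphic to its order type. Hence, for $\alpha\ge1$,
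\begin{equation}\label{eq:CB}
K^{(\alpha)}\neq\emptyset\iff\text{the order type of $K$ is greater than }\omega^\alpha .
\end{equation}
From now on $n\ge2$.

\section{Log canonical models of complete metrics}

Let $\sigma\ne0$ be a rational $m$-canonical form, $m\ge1$, and let $E$ be a prime divisor on a smooth birational model. Put
$$E(\sigma):=\ord_E\sigma+m .$$
We call $\sigma$ \emph{cuspidal} if $E(\sigma)>0$ for all $E$. For a projective snc pair $(X,B)$ with coefficients in $\Q\cap[0,1]$, we regard
$$R=R(X,B):=\bigoplus_m H^0\big(X,\lfloor m(K_X+B)\rfloor\big)$$
as a ring of forms. We set
$$\vol R:=\vol(K_X+B),\qquad A_R(E):=\inf\{E(\sigma)/m:\ m\ge1,\ 0\ne\sigma\in R_m\}.$$
If $B$ is reduced, then $\sigma\in R_m$ is cuspidal exactly when it vanishes along $B$ as a section of $m(K_X+B)$.

The next statement is a standard consequence of the existence of good minimal models for log canonical pairs (\cite{OAI}, \cite[Theorem 1.1]{HJL}).

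\begin{theorem}\label{thm:fg}
If $\vol R>0$, then $R$ is finitely generated and $X\dashrightarrow Y:=\operatorname{Proj}R$ is a birational contraction onto a normal variety. If $B_Y$ is the image of $B$, then $(Y,B_Y)$ is log canonical, $K_Y+B_Y$ is ample, and $R_m=H^0(Y,m(K_Y+B_Y))$ for all sufficiently divisible $m$.
\end{theorem}

It follows that $A_R(E)$ is the log discrepancy of $E$ for $(Y,B_Y)$, and that the infimum is attained. For divisible $m$, the number $E(\sigma)-mA_R(E)$ is the order along $E$ of $\sigma$ as a section of $m(K_Y+B_Y)$. So the cuspidal forms are the sections vanishing on the non-klt locus $\nklt(Y,B_Y)$. By ampleness,
\begin{equation}\label{eq:nklt}
E\text{ is centered in }\nklt(Y,B_Y)\iff E(\sigma)>mA_R(E)\text{ for all $m\ge 1$ and all cuspidal }\sigma\in R_m .
\end{equation}

For $M=X\setminus D$, the ring $R(M):=R(X,D)$ does not depend on the compactification. The following proposition can also be derived from \cite{BG,FS}. We give a direct proof.

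\begin{proposition}\label{prop:model}
Let $M$ be a K\"ahler--Einstein manifold. Then $\vol(M)=\vol R(M)$, and the map to the log canonical model identifies $M$ with $Y\setminus\nklt(Y,B_Y)$.
\end{proposition}

\begin{proof}
Let $s$ be a section defining $D$ and $dV$ a smooth volume form on $X$. The Schwarz lemma for volume forms on punctured polydiscs gives
\begin{equation}\label{eq:schwarz}
\eta^n\le C|s|^{-2}dV .
\end{equation}
So $\log\eta^n$ extends to a plurisubharmonic weight on $K_X+D$, whose non-pluripolar mass is $\vol(M)$. By \cite{BEGZ}, $K_X+D$ is big and $\vol(M)\le\vol R(M)$.

\emph{Step 1: $M$ is open in $Y$.} Let $x\in M$. For large $m$, the $L^2$ estimates on complete K\"ahler manifolds \cite{Dem} give sections $\sigma$ of $mK_M$ which generate the $1$-jets at $x$ and satisfy $\int_M|\sigma|^2(\eta^n)^{1-m}<\infty$. By \eqref{eq:schwarz} their poles along $D$ have order at most $m-1$. So they are cuspidal elements of $R(M)$. Hence $M\to Y$ is a birational immersion, and it is an open embedding by Zariski's main theorem. The divisorial part of $Y\setminus M$ is $B_Y$.

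We may now take for $X$ a sequence of blow-ups of $Y$ with centers over $Y\setminus M$. Then $K_X+D$ is $\Q$-linearly equivalent to the sum of an ample divisor and an effective divisor supported in $D$. The Carlson--Griffiths construction gives a smooth volume form $\Theta_0$ on $M$ such that $\ddc\log\Theta_0$ is a K\"ahler metric of Poincar\'e type and
$$c|s|^{k}dV\le\Theta_0\le C|s|^{-2}dV$$
for some $k>0$. In particular $(\ddc\log\Theta_0)^n\ge c_\epsilon|s|^{-2+\epsilon}dV$ for every $\epsilon>0$.

\emph{Step 2: cuspidal forms decay.} Let $\sigma\in R(M)_m$ be cuspidal. The volume form $\Theta_\sigma:=|\sigma|^{2/m}$ is at most $C|s|^{-2+2/m}dV$. For small $\epsilon>0$ put
$$\Theta_1:=\Theta_\sigma^{1-\epsilon}\Theta_0^\epsilon,\qquad\Theta:=\Theta_\sigma+\Theta_1\le C|s|^{-2+2(1-\epsilon)/m}dV .$$
Away from the zeros of $\sigma$ we have
$$\ddc\log\Theta\ge\epsilon\,\frac{\Theta_1}{\Theta}\,\ddc\log\Theta_0\ge c|s|^{(k+2)\epsilon}\,\ddc\log\Theta_0 .$$
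If $\epsilon$ is small enough, this gives $(\ddc\log\Theta)^n\ge c|s|^{-1/m}\Theta$. By the arithmetic-geometric mean inequality, $u:=\log(\Theta/\eta^n)$ satisfies
$$\operatorname{tr}_\eta\ddc u\ge c|s|^{-1/(mn)}e^{u/n}-n .$$
Let $r$ be the distance to a point $x\in M$. Since $\eta$ is complete, $u+2n\log(1-r^2)$ attains its maximum on the ball $B(x,1)$. At a maximum point, Laplacian comparison and Calabi's trick give $\operatorname{tr}_\eta\ddc u\le C(1-r^2)^{-2}$. Therefore
$$e^{u(x)}\le C\sup_{B(x,1)}|s|^{1/m}.$$
As $x$ goes to infinity, $B(x,1)$ leaves every compact set. So $\Theta_\sigma/\eta^n$ is bounded and tends to $0$ at infinity.

\emph{Step 3: conclusion.} Put $\Theta_Y:=(\sum|\tau_i|^2)^{1/m}$, where $(\tau_i)$ is a basis of $R(M)_m$ and $m$ is sufficiently divisible. By \eqref{eq:schwarz}, the function $\log(\eta^n/\Theta_Y)$ is bounded above near the general points of $B_Y$. It therefore extends to a quasi-plurisubharmonic function on the normal variety $Y$, and $\eta^n\le C\Theta_Y$. By Step 2, every cuspidal form vanishes on $Y\setminus M$. So $Y\setminus M\subset\nklt(Y,B_Y)$. The opposite inclusion holds because $M$ is smooth and disjoint from $B_Y$.

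Finally, fix a cuspidal $\sigma\in R(M)_m$ and apply Step 2 to the forms $\sigma\tau_i^j$. We get $\eta^n\ge c_j(\Theta_Y^j\Theta_\sigma)^{1/(j+1)}$. Monotonicity of non-pluripolar masses \cite[Theorem 1.16]{BEGZ} gives $\vol(M)\ge(\frac{j}{j+1})^n\vol R(M)$. We let $j\to\infty$.
\end{proof}

\section{Toroidal boundary conditions}

The reduction to toroidal valuations in this section goes back to \cite{HMX13}.

Let $(Z,\Delta)$ be a projective snc pair with $\Delta$ reduced. A stratum $\tau$ of codimension $k$ lies on $k$ components of $\Delta$. Let $\N^\tau\simeq\N^k$ be the set of monomial valuations at the generic point of $\tau$ with integer weights along these components. The sets $\N^\tau$ glue along their faces to a set $\Sigma$. We identify a component $\rho$ of $\Delta$ with the corresponding basis vector, and write $|v|$ for the sum of the coordinates of $v\in\Sigma$.

The primitive vectors of $\Sigma$ are exactly the prime divisors over $Z$ of log discrepancy $0$ for $(Z,\Delta)$. Every other prime divisor has log discrepancy at least $1$. We extend $E(\sigma)$ and $A_R(E)$ to $\Sigma$ by homogeneity. For $\sigma\in R(Z,\Delta)_m$, the number $v(\sigma)$ is the value of $v$ on a local equation of the section $\sigma$. So it is nondecreasing in $v$, and
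\begin{equation}\label{eq:lin}
v(\sigma)\ge|v|\min_\rho\rho(\sigma).
\end{equation}

Let $\beta$ be a finitely supported function from the primitive vectors to $\Q\cap[0,1]$. Define $R_\beta\subset R(Z,\Delta)$ by the conditions $p(\sigma)\ge m\beta(p)$ in degree $m$. Blow up strata until the support of $\beta$ appears, and give each component $p$ of the total transform of $\Delta$ the coefficient $1-\beta(p)$. Then $R_\beta$ is the ring of the resulting snc pair, so Theorem \ref{thm:fg} applies to it.

A \emph{lower set} is a subset $T\subset\Sigma$ which contains $0$ and is stable under decreasing coordinates. Its complement has finitely many minimal elements, by Dickson's lemma. Put
$$R_T:=\bigoplus_m\{\sigma\in R(Z,\Delta)_m:\ v(\sigma)\ge m\text{ for all }v\notin T\}.$$
This is $R_\beta$, where $\beta(p)=1/a$ for each minimal element $ap$ of the complement. We write $\vol(T)$, $A_T$ and $(Y_T,B_T)$ for the objects attached to $R_T$. The coefficients of $B_T$ are \emph{standard}: they equal $1$ or $1-1/a$ with $a$ a positive integer.

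For rational $\epsilon\in(0,1]$, let $R_T^\epsilon\subset R_T$ be defined by the further conditions $\rho(\sigma)\ge\epsilon m$ for all $\rho$. This amounts to opening the cusps along $\Delta$ to cone angle $2\pi\epsilon$. The ring $R_T^\epsilon$ is again of the form $R_\beta$, and $\vol R_T^\epsilon\to\vol(T)$ as $\epsilon\to0$ by continuity of the volume. Its forms of positive degree are cuspidal. Conversely, a cuspidal form of degree $m$ in $R_T$ lies in $R_T^{\epsilon}$ for $\epsilon\le1/m$.

\begin{definition}
A lower set $T$ is \emph{admissible} if
\begin{itemize}
\item[(a)] $\vol(T)>0$ and $T=\{v:A_T(v)<1\}$;
\item[(b)] every nonzero $v\in T$ is centered in $\nklt(Y_T,B_T)$.
\end{itemize}
We denote by $\mathcal A$ the set of admissible lower sets.
\end{definition}

We use two results of Hacon--McKernan--Xu. Part (i) combines \cite[Theorem 1.3]{HMX14} and \cite[Theorem 3.1]{HMX13}, followed by resolution in families and base change. Part (ii) is \cite[Theorem 1.8]{HMX13}.

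\begin{theorem}\label{thm:HMX}
(i) For each $V>0$ there are finitely many projective log smooth families with reduced boundary, over smooth irreducible bases, whose strata have irreducible fibers, with the following property. If $(X,D)$ is a reduced snc pair of dimension $n$ with $0<\vol(K_X+D)\le V$, then $X$ is birational to a fiber $(Z,\Delta)$ in such a way that every prime divisor of $Z$ not in $\Delta$ is the transform of a divisor of $X$ not in $D$.

(ii) In a projective log smooth family with coefficients in $[0,1]$, the volume of the log canonical divisor is constant.
\end{theorem}

All fibers of one family in (i) have the same $\Sigma$.

\begin{lemma}\label{le:fiber}
In each of these families, $\vol(T)$ and the set $\mathcal A$ do not depend on the fiber.
\end{lemma}

\begin{proof}
Strata can be blown up in the family, so $\vol R_\beta$ is constant. Assume it is positive. Let $p$ be primitive and $a\in\Q\cap[0,1]$, and replace $\beta(p)$ by $\max\{\beta(p),a\}$. If $A_{R_\beta}(p)\ge a$, the ring does not change. Otherwise the sections of an ample divisor are forced to vanish along $p$ to an order proportional to their degree, and the volume drops \cite{FKL}. Hence $\min\{A_{R_\beta}(p),1\}$ does not depend on the fiber. This settles (a).

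By \eqref{eq:nklt}, and because the infimum defining $A_{R_T^\epsilon}$ is attained, a vector $p$ is centered in $\nklt(Y_T,B_T)$ if and only if $A_{R_T^\epsilon}(p)>A_T(p)$ for all small $\epsilon$. When $A_T(p)<1$, this does not depend on the fiber either.
\end{proof}

\begin{lemma}\label{le:encode}
If $M$ is a K\"ahler--Einstein manifold with $\vol(M)\le V$, then $R(M)=R_T$ for an admissible $T$ on one of these fibers.
\end{lemma}

\begin{proof}
Take the fiber $(Z,\Delta)$ given by Theorem \ref{thm:HMX}. The prime divisors of $Z$ not in $\Delta$ are divisors of $M$, so $R(M)\subset R(Z,\Delta)$. A form $\sigma\in R(Z,\Delta)_m$ lies in $R(M)$ if and only if $E(\sigma)\ge m$ for every prime divisor $E$ of $M$. This inequality is automatic unless $E\in\Sigma$.

Put $A:=A_{R(M)}$ and $T:=\{v\in\Sigma:A(v)<1\}$. This is a lower set, and $R(M)\subset R_T$. Since $M$ is a smooth open subset of $Y$ disjoint from $B_Y$, every divisor centered in $M$ has $A\ge1$. In particular the divisors of $M$ are not in $T$, so $R_T=R(M)$. The nonzero elements of $T$ are centered in $Y\setminus M$, which is the non-klt locus by Proposition \ref{prop:model}.
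\end{proof}

We give the set of lower sets the topology of pointwise convergence. It is a compact metrizable space.

\begin{lemma}\label{le:compact}
If $T_j\to T$, then $T_j\subset T$ for large $j$ and $\vol(T_j)\to\vol(T)$. The set $\mathcal A$ is compact.
\end{lemma}

\begin{proof}
For large $j$, no minimal element of $\Sigma\setminus T$ lies in $T_j$, so $T_j\subset T$. Fix $\epsilon$. For large $j$, the set $T_j$ contains every $v\in T$ with $|v|<1/\epsilon$. By \eqref{eq:lin},
\begin{equation}\label{eq:sandwich}
R_T^\epsilon\subset R_{T_j}\subset R_T .
\end{equation}
This proves the convergence of the volumes.

Suppose that the $T_j$ are admissible. Then $\vol(T)>0$. For $v\in T$ and large $j$ we have $A_T(v)\le A_{T_j}(v)<1$, while $A_T\ge1$ outside $T$. So (a) holds. If (b) fails at $v$, then $v(\sigma)=mA_T(v)$ for some cuspidal $\sigma\in R_T$ of degree $m$. By \eqref{eq:sandwich}, $\sigma\in R_{T_j}$ for large $j$. Since $v(\sigma)\le mA_{T_j}(v)$ and $v\in T_j$, this contradicts (b) for $T_j$.
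\end{proof}

\section{Upper bound for the order type}

\subsection{Discussion}

Consider a corner of a surface, and impose $v(\sigma)\ge m$ for two vectors $(a,b)$ and $(a-1,t)$. As $t\to\infty$ the lower set grows and the volumes accumulate, although the half-lines contained in the lower set stay the same. Repeating this produces accumulation of infinite order. But for large $t$ the two new curves meet at a singular klt point, which Proposition \ref{prop:model} does not allow. We will show that condition (b) excludes every variation of this kind, in all dimensions.

For a stratum $\tau$ and a set $J$ of coordinates of $\N^\tau$, put
$$T_{\tau,J}:=\{\bar v\in\N^{\tau\setminus J}:\ \bar v+\N^J\subset T\}.$$
This set is stable under decreasing coordinates, and it may be empty. Let $\partial T$ be the collection of the $T_{\tau,J}$ with $|J|=1$. It records the coordinate half-lines contained in $T$. For admissible $T$ we have $\N\rho\subset T$ if and only if $A_T(\rho)=0$.

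\subsection{Rigidity}

\begin{proposition}\label{prop:rigid}
Let $T\subset T'$ be admissible. Then $T=T'$ in each of the following cases:
\begin{itemize}
\item[(i)] $\partial T=\partial T'$;
\item[(ii)] $T$ and $T'$ contain the same half-lines $\N\rho$, and $\nklt(Y_{T'},B_{T'})$ is finite.
\end{itemize}
\end{proposition}

\begin{proof}
Write $A,Y,B$ and $A',Y',B'$ for the objects attached to $T$ and $T'$. The inclusions of rings give $A\ge A'\ge A_{Z,\Delta}$, where $A_{Z,\Delta}$ is the log discrepancy of $(Z,\Delta)$. In both cases $A$ and $A'$ vanish on the same components of $\Delta$. Let $I$ be the set of these components.

Choose a dlt modification $(W,B_W)\to(Y,B)$ on which every $\rho\in I$ appears as a divisor \cite[Section 1.4]{Kol}. The coefficients of $B_W$ are standard. Let $X$ be a common log resolution of the pairs $(Z,\Delta)$, $(W,B_W)$ and $(Y',B')$, on which all the boundaries and exceptional divisors together are snc. Let $L$ and $L'$ be the pull-backs to $X$ of $K_Y+B$ and $K_{Y'}+B'$. They are nef, and
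$$F:=L'-L=\sum_E\big(A(E)-A'(E)\big)E\ge0 .$$

\emph{We claim that $F$ is disjoint from the transform $\tilde\rho\subset X$ of each $\rho\in I$.} Since $A(\rho)=A'(\rho)$, the restriction $F|_{\tilde\rho}$ is a well-defined effective divisor. In case (ii), $\tilde\rho$ maps to a point of $Y'$. So $-F|_{\tilde\rho}\equiv L|_{\tilde\rho}$ is nef, and $F|_{\tilde\rho}=0$.

In case (i), let $S\subset W$ be the image of $\tilde\rho$. It is normal. Over $S$ the divisor $F|_{\tilde\rho}$ is numerically equivalent to $L'|_{\tilde\rho}$, hence nef. By the negativity lemma \cite[Lemma 3.39]{KM}, it is enough to show that $F|_{\tilde\rho}$ is exceptional over $S$. Suppose it is not. Then there are a component $E$ of $F$ and a component $G$ of $E\cap\tilde\rho$ whose image in $S$ is a divisor.

The coefficient of this divisor in the different of $(W,B_W)$ on $S$ is $1-A(E)$. Adjunction preserves standard coefficients \cite[Section 3.3]{Kol}, and $A(E)>A'(E)\ge0$. So $A(E)=1/a$ for a positive integer $a$, and $A'(E)<1/a$. The integer $A_{Z,\Delta}(E)$ is then less than $1$, so it is $0$.

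For an integer $t\ge1$, let $v_t$ be the monomial valuation at the generic point of $G$ with weights $a$ along $E$ and $t$ along $\tilde\rho$. The three log discrepancies are linear in the weights, so
$$A_{Z,\Delta}(v_t)=0,\qquad A(v_t)=1,\qquad A'(v_t)=aA'(E)<1 .$$
Thus $v_t\in\Sigma$ and $v_t\in T'\setminus T$. The center of $v_t$ on $Z$ is the image of $G$. It is a stratum $\tau\subset\rho$ which does not depend on $t$. If the $z_i$ are local equations of the components of $\Delta$ through $\tau$, then
$$v_t(z_i)=a\ord_Ez_i+t\ord_{\tilde\rho}z_i .$$
So $v_t=v_1+(t-1)\rho$ in $\N^\tau$. This half-line lies in $T'$ and misses $T$, which contradicts $\partial T=\partial T'$. The claim is proved.

Let $C_\rho\subset Y'$ be the image of $\tilde\rho$. A form in $R_{T'}$ which vanishes on all the $C_\rho$, $\rho\in I$, has positive order on every component of $\Delta$. So it is cuspidal. By ampleness,
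$$\nklt(Y',B')\subset\bigcup_{\rho\in I}C_\rho .$$
The divisor $-F$ is nef over $Y'$. By \cite[Lemma 3.39]{KM}, every fiber of $X\to Y'$ is contained in the support of $F$ or disjoint from it. By the claim, $F$ does not meet the preimage of $\nklt(Y',B')$.

Now let $v\in T'$ be nonzero. By (b) it is centered in $\nklt(Y',B')$. Hence $A(v)-A'(v)=v(F)=0$, so $A(v)<1$ and $v\in T$.
\end{proof}

\subsection{An ordinal rank}

We attach an ordinal to a lower set. Invariants of this kind are familiar for monomial ideals and modules; see \cite{AP,Cor}.

Let $T^\circ_{\tau,J}$ be the set of points of $T_{\tau,J}$ that lie on no coordinate half-line contained in $T_{\tau,J}$. Each such point has only finitely many points of $T_{\tau,J}$ above it, so it lies below a maximal one. By Dickson's lemma, $T^\circ_{\tau,J}$ is finite. Its complement in $T_{\tau,J}$ is determined by the sets $T_{\tau,J'}$ with $|J'|=|J|+1$. Put
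$$m_j(T):=\sum_\tau\sum_{|J|=j}\#T^\circ_{\tau,J},\qquad r(T):=\omega^{n-2}m_n(T)+\dots+\omega\, m_3(T)+m_2(T).$$

Let $T\subset T'$, and suppose that $T_{\tau,J}\ne T'_{\tau,J}$ for some $\tau$ and some $J$ with $|J|\ge2$. Take $j=|J|$ as large as possible. Then $m_i(T)=m_i(T')$ for $i>j$ and $m_j(T)<m_j(T')$. So $r(T)<r(T')$. If there is no such $J$, then $r(T)=r(T')$. In particular
$$r(T)\le r(\Sigma)<\omega^{n-1}.$$

\begin{lemma}\label{le:drop}
If $T_j\to T$ in $\mathcal A$ and $T_j\ne T$ for all $j$, then $r(T_j)<r(T)$ for large $j$.
\end{lemma}

\begin{proof}
Suppose not. After passing to a subsequence, $T_j\subset T$ and $(T_j)_{\tau,J}=T_{\tau,J}$ whenever $|J|\ge2$. For $|J|=1$, the difference $T_{\tau,J}\setminus(T_j)_{\tau,J}$ is then contained in the finite set $T^\circ_{\tau,J}$. So we may assume that $\partial T_j$ does not depend on $j$.

The set $T_1$ is the union of its coordinate half-lines and a finite set. The half-lines lie in every $T_j$. The finite set lies in $T$, hence in $T_j$ for large $j$. So $T_1\subset T_j$ for large $j$, and $T_1=T_j$ by Proposition \ref{prop:rigid}. Letting $j\to\infty$ gives $T_1=T$, a contradiction.
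\end{proof}

\begin{proposition}\label{prop:upper}
For every $V>0$, the set $\V_n\cap[0,V]$ is well ordered, of order type less than $\omega^{\omega^{n-1}}$.
\end{proposition}

\begin{proof}
Fix one of the families of Theorem \ref{thm:HMX}. By Lemma \ref{le:drop} and transfinite induction, $r\ge\alpha$ on $\mathcal A^{(\alpha)}$. So $\mathcal A^{(\alpha)}$ is empty for $\alpha=r(\Sigma)+1<\omega^{n-1}$.

By Lemma \ref{le:compact}, the set $K:=\vol(\mathcal A)$ is compact. It contains no strictly decreasing sequence, because $T_j\to T$ implies $\vol(T_j)\le\vol(T)=\lim\vol(T_j)$ for large $j$. Since $\vol$ is continuous on the compact space $\mathcal A$, we have $K^{(\alpha)}\subset\vol(\mathcal A^{(\alpha)})=\emptyset$.

By Lemmas \ref{le:fiber} and \ref{le:encode}, $\V_n\cap[0,V]$ lies in a finite union of such sets $K$. The $\alpha$-th derivative of this union is empty for some $\alpha<\omega^{n-1}$. We conclude by \eqref{eq:CB}.
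\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wang}]
Suppose that these manifolds give infinitely many distinct lower sets in one family. We may assume that all of them contain the same half-lines $\N\rho$. By Maclagan's theorem \cite{Mac} and Dickson's lemma, every sequence of lower sets in $\N^k$ has a nondecreasing subsequence. Applying this to each stratum, we find two of our sets with $T\subsetneq T'$.

Work on the fiber attached to the manifold which gave $T'$. There $\nklt(Y_{T'},B_{T'})$ is finite, and $T$ is admissible by Lemma \ref{le:fiber}. This contradicts Proposition \ref{prop:rigid}(ii). So there are finitely many volumes.

By \cite[Theorem 1.1]{HMX18}, log canonical pairs $(Y,B_Y)$ of fixed dimension and volume, with $B_Y$ reduced and $K_Y+B_Y$ ample, form a bounded family. Proposition \ref{prop:model} gives $M=Y_{\rm reg}\setminus B_Y$. After stratifying the base and taking simultaneous log resolutions, Ehresmann's theorem leaves finitely many diffeomorphism types.
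\end{proof}

\section{Dehn fillings}

As in \cite{AL}, we modify a pair at corners of its boundary. We need the added part to be smooth, and this is arranged by the following combinatorial construction.

\subsection{Chains of lattice points}

Let $d\ge0$. For $w_1,\dots,w_k\in\Z_{>0}^d$ put
$$\Pi(w_1,\dots,w_k):=\conv(w_1,\dots,w_k)+\R_{\ge0}^d .$$
Each facet of this polyhedron is cut out by a unique integral affine function which is nonnegative on the polyhedron and has primitive linear part. We call it a \emph{facet function}. Its linear part has nonnegative coefficients.

\begin{definition}
A sequence $(w_1,\dots,w_k)$, $k\ge1$, is a \emph{chain} if for every $j<k$:
\begin{itemize}
\item[(i)] $w_{j+1}\notin\Pi(w_1,\dots,w_j)$;
\item[(ii)] every facet function of $\Pi(w_1,\dots,w_j)$ takes at $w_{j+1}$ either the value $-1$ or a positive value.
\end{itemize}
\end{definition}

By Dickson's lemma, a chain cannot be extended indefinitely. So we can define its \emph{rank} by $\rk w:=\sup(\rk w'+1)$, where $w'$ runs over the extensions of $w$ by one term.

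\begin{lemma}\label{le:chains}
For every $\alpha<\omega^d$ there is a one-term chain in $\Z_{>0}^d$ of rank at least $\alpha$.
\end{lemma}

\begin{proof}
We use induction on $d$. The case $d=0$ is trivial. Let $d\ge1$ and write points as $(x_1,x')$. Say that a chain is \emph{pointed at $c$} if exactly one term has $x_1=c$ and all the others have $x_1>c$. It is enough to prove, by induction on $a\in\N$, that a chain pointed at an integer at least $2a+1$ has rank at least $\omega^{d-1}a$.

Let $a\ge1$, and consider a chain pointed at $c+1\ge2a+1$. Let $\Pi$ be its polyhedron and $(c+1,p)$ its distinguished term. Call \emph{old} the facet functions of $\Pi$ other than $x_1-c-1$. Each of them involves $x'$. So we can choose an integer vector $q\ge2p$ such that the old functions are positive on $\{c-1,c\}\times(q+\R_{\ge0}^{d-1})$.

Let $\gamma<\omega^{d-1}$. From now on we consider chains $(u_1,\dots,u_j)$ in $q+\Z_{>0}^{d-1}$, with the rank computed inside this set. By induction on $d$ and translation, there is a $u_1$ of rank at least $\gamma$.

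Append $(c,u_1)$ to the given chain. Then append $(c-1,l)$, where $l\ge2u_1$ is so large that all facet functions of the current polyhedron, except $x_1-c$, are positive at this point. Both steps are allowed. We claim that for every chain $(u_1,\dots,u_j)$ we may go on to append $(c,u_2),\dots,(c,u_j)$.

Let $\Pi^*$ be the polyhedron of the sequence obtained in this way, and let $\Pi':=\Pi(u_1,\dots,u_j)$. For a facet function $\lambda$ of $\Pi'$ put
$$\lambda^+:=\lambda(x')-(x_1-c)\lambda(p),\qquad\lambda^-:=\lambda(x')+(x_1-c)\lambda(l).$$
We show that $\Pi^*$ is the set where $x_1-c+1$, the old functions and all the $\lambda^\pm$ are nonnegative.

Write $\lambda=\langle\xi,\cdot\rangle-b$. Then $\xi\ge0$ and $2\langle\xi,p\rangle\le b\le\langle\xi,u_1\rangle$. Hence
$$\lambda(p)\le0,\qquad-b-2\lambda(p)\ge0,\qquad\lambda(p)+\lambda(l)\ge0 .$$
The function $\lambda^+$ vanishes at $(c+1,p)$ and is nonnegative at each $(c,u_i)$. It is nonnegative at the terms with $x_1\ge c+2$ by the first two inequalities, and at $(c-1,l)$ by the third. The function $\lambda^-$ vanishes at $(c-1,l)$, and $\lambda^-\ge\lambda^+$ for $x_1\ge c$. All linear parts have nonnegative coefficients. So the listed functions are nonnegative on $\Pi^*$.

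Conversely, suppose that they are nonnegative at a point $x$. If $x_1\ge c+1$, then $x\in\Pi$. If $c\le x_1<c+1$, the inequalities $\lambda^+\ge0$ say that $x$ lies on a segment from $(c+1,p)$ to $\{c\}\times\Pi'$. If $c-1<x_1\le c$, the inequalities $\lambda^-\ge0$ say the same with $(c-1,l)$. The case $x_1=c-1$ follows by taking limits. So $x\in\Pi^*$.

Thus every facet function of $\Pi^*$ is in the list. At $(c,u_{j+1})$ the listed functions are positive or equal to some $\lambda(u_{j+1})$, and one of the latter values is $-1$. This proves the claim by induction on $j$.

All the resulting chains are pointed at $c-1$, so they have rank at least $\omega^{d-1}(a-1)$. By induction on the rank of $(u_1,\dots,u_j)$, the corresponding chain has rank at least $\omega^{d-1}(a-1)+\rk(u_1,\dots,u_j)$. So the given chain has rank greater than $\omega^{d-1}(a-1)+\gamma$ for every $\gamma<\omega^{d-1}$, as required.
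\end{proof}

From now on $d=n-2$. Let $(w_1,\dots,w_k)$ be a chain with polyhedron $\Pi$. Consider the cone in $\R^{d+1}$ generated by the vectors $(e_i,0)$, $i\le d$, and $(w_j,1)$. We give it the placing triangulation \cite{DRS}. We start with the cone spanned by the $(e_i,0)$ and $(w_1,1)$. At each step we join $(w_{j+1},1)$ to the facets whose function takes the value $-1$ there.

The new vector lies on no facet hyperplane. So, by induction, every facet is a single cone of the triangulation. The new vector has lattice distance one from each facet to which it is joined. So all cones of the triangulation are unimodular.

Choose positive integers $t_1,\dots,t_k$, and let $f$ be the function which is linear on each cone, with $f(e_i,0)=0$ and $f(w_j,1)=t_j$. We call $t_1,\dots,t_k$ \emph{heights} if $f$ is strictly convex with respect to the triangulation. Any $t_1$ is allowed. Given heights for $(w_1,\dots,w_j)$, every large enough $t_{j+1}$ is allowed. Put
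$$v_j:=(w_j,t_j,t_j+1)\in\Z_{>0}^n,\qquad P:=\conv(v_1,\dots,v_k)+\R_{\ge0}^n .$$

\begin{lemma}\label{le:fan}
The closed cones over the facets of $P$ form a simplicial fan subdividing $\R_{\ge0}^n$, with rays generated by $e_1,\dots,e_n,v_1,\dots,v_k$. Every cone of this fan which contains no $e_i$ is unimodular.
\end{lemma}

\begin{proof}
We have
$$P=\{(x,y,z):\ x\in\Pi,\ y\ge f(x,1),\ z\ge f(x,1)+1\}.$$
Each maximal cone of the triangulation gives two facets of $P$. They are spanned by the lifts of its $d+1$ generators together with $e_{n-1}$ or with $e_n$. Each facet of $\Pi$ gives one facet of $P$, spanned by the lifts of its $d$ generators together with $e_{n-1}$ and $e_n$. There are no other facets. In each case there are $n$ generators, so the fan is simplicial.

The map $(x,y,z)\mapsto(x,z-y)$ sends $v_j$ to $(w_j,1)$. It sends the vectors $v_j$ lying in one cone of the fan to part of a basis of $\Z^{d+1}$. So these vectors are part of a basis of $\Z^n$.
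\end{proof}

To a chain with heights we attach the number
$$\delta:=n!\,\operatorname{Leb}\{u\in\R_{\ge0}^n:\ \min_j\langle u,v_j\rangle<1\}.$$
Extend the chain by one term, of height $t_{k+1}$. Since $v_{k+1}\notin P$, the number $\delta$ increases strictly. The increase is at most $n!$ times the measure of the simplex $\{u\ge0:\langle u,v_{k+1}\rangle<1\}$. Therefore
\begin{equation}\label{eq:loss}
0<\delta_{\rm new}-\delta\le t_{k+1}^{-2}.
\end{equation}
In the same way, a one-term chain has $0<\delta\le t_1^{-2}$.

\subsection{The filled manifolds}

Let $N\ge1$, and let $\Delta\subset\mathbb P^n$ be a union of $N+n+2$ hyperplanes in general position. Then $K_{\mathbb P^n}+\Delta\sim(N+1)H$, where $H$ is a hyperplane. Choose $N$ corners of $\Delta$, that is, points lying on $n$ of the hyperplanes. For each of them choose a chain with heights, and let $\delta_1,\dots,\delta_N$ be the associated numbers.

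At each chosen corner, use the $n$ hyperplanes as coordinate hyperplanes and perform the toric modification given by Lemma \ref{le:fan}. We obtain a morphism $\pi:Y\to\mathbb P^n$ which is an isomorphism away from these corners. Let $B$ be the strict transform of $\Delta$ and put $M:=Y\setminus B$.

\begin{proposition}\label{prop:fill}
$M$ is a K\"ahler--Einstein manifold whose metric has bounded curvature, and
$$\vol(M)=(N+1)^n-\delta_1-\dots-\delta_N .$$
\end{proposition}

\begin{proof}
Let $E$ be the reduced exceptional divisor of $\pi$. Since $\pi$ is toroidal,
$$K_Y+B\sim(N+1)\pi^*H-E .$$
The divisor $-E$ is $\pi$-ample, because the fan consists of the domains of linearity of the concave function which equals $1$ on $\partial P$.

Near a chosen corner, the ideal $\mathfrak a_r:=\pi_*\mathcal O_Y(-rE)$ is generated by the monomials whose exponent $u$ satisfies $\langle u,v_j\rangle\ge r$ for all $j$. The $v_j$ have positive entries, so $\mathfrak a_r$ contains the $r$-th power of the maximal ideal. It is therefore generated there by monomials of degree at most $r$. Multiplying them by $r$-th powers of linear forms through the other chosen corners, we see that $\mathfrak a_r\otimes\mathcal O(Nr)$ is globally generated. So $N\pi^*H-E$ is nef. As $a\pi^*H-E$ is ample for large $a$, the divisor $K_Y+B$ is ample. The colength of $\mathfrak a_r$ is $(\sum\delta_i)r^n/n!+o(r^n)$, which gives
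$$(K_Y+B)^n=(N+1)^n-\sum\delta_i .$$

By Lemma \ref{le:fan}, $M$ is smooth. Moreover, $(Y,B)$ is locally the quotient of $\C^n$, with a union of coordinate hyperplanes, by a finite group acting freely outside these hyperplanes. The ample divisor $K_Y+B$ has a Hermitian metric which is smooth and of positive curvature in these charts; one glues local weights by a regularized maximum.

The Carlson--Griffiths volume form $\Psi$ of this metric defines a complete K\"ahler metric $\eta_0=\ddc\log\Psi$ on $M$, of Poincar\'e type in the charts. The charts are \'etale over $M$. So $\eta_0$ has bounded geometry in quasi-coordinates, and $\log(\Psi/\eta_0^n)$ is bounded with all its derivatives, exactly as in \cite{Kob}. Under these conditions the theorem of Cheng--Yau \cite{CY,Kob} gives a complete K\"ahler--Einstein metric of bounded curvature; see also \cite{TY}.

The pair $(Y,B)$ is log canonical with $K_Y+B$ ample, so it is the log canonical model of $M$. The volume is then given by Proposition \ref{prop:model}.
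\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:upper}, $\V_n$ is well ordered, of order type at most $\omega^{\omega^{n-1}}$. Let $\mathcal W\subset\V_n$ be the set of volumes obtained in Proposition \ref{prop:fill}. It remains to show that $\mathcal W$ has at least this order type.

Let $K\subset\R$ be the closure of the set of all the numbers $\delta$. If a chain has rank at least $\alpha$, then its number $\delta$ lies in $K^{(\alpha)}$, whatever the heights. This follows by transfinite induction: at a successor step, extend the chain, let the new height tend to infinity and use \eqref{eq:loss}. Now apply Lemma \ref{le:chains} and let $t_1\to\infty$. We get $0\in K^{(\alpha+1)}$ for all $\alpha<\omega^{n-2}$. Hence
$$0\in K^{(\omega^{n-2})}.$$

Let $K_1,K_2\subset\R$ be compact, $x\in K_1^{(\alpha)}$ and $y\in K_2^{(\gamma)}$. Then $x+K_2\subset(K_1+K_2)^{(\alpha)}$, and so $x+y\in(K_1+K_2)^{(\alpha+\gamma)}$. The set $K$ is compact, since $\delta\le1$. Using $N$ corners, we obtain
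$$(N+1)^n\in\overline{\mathcal W}^{\,(\omega^{n-2}N)} .$$
The closure of a well-ordered subset of $\R$ is well ordered. By \eqref{eq:CB}, the order type of $\overline{\mathcal W}$ exceeds $\omega^{\omega^{n-2}N}$. The isolated points of $\overline{\mathcal W}$ belong to $\mathcal W$, and they include the points indexed by successor ordinals. So $\mathcal W$ has order type at least $\omega^{\omega^{n-2}N}$. The supremum of these ordinals over $N$ is $\omega^{\omega^{n-1}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
Take $N=1$ in Proposition \ref{prop:fill}, so that $\vol(M)<2^n$. Since $d\ge1$, Lemma \ref{le:chains} gives chains of any length $k$. Put $M_0:=\mathbb P^n\setminus\Delta$, which has $b_1(M_0)=n+2$. The complement of $M_0$ in $M$ is a divisor with $k$ irreducible components. The exact sequence
$$H^1(M_0,\Q)\to H^2(M,M_0;\Q)=\Q^k\to H^2(M,\Q)$$
gives $b_2(M)\ge k-n-2$.
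\end{proof}

\end{document}
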